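\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newenvironment{proof}{{\noindent\bf Proof.}}{\Punkt}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\wb}{\overline}
\newcommand{\cj}[2]{{}^{#1}\!#2}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\av}{av}

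\begin{document}
\begin{center}
{\Large\bf Non-discrete, compactly generated simple\\[2mm]
totally disconnected groups are not amenable}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
We show that a non-discrete, compactly generated, topologically simple,
totally disconnected locally compact group is never amenable. This
answers a question of Caprace, Reid and Willis. It follows that every
compactly generated amenable locally compact group is almost connected or
has an infinite discrete quotient, and that the commensurated subgroups
of a finitely generated, just infinite amenable group are finite or of
finite index.
\end{abstract}
{\bf Classification:} primary 22D05; secondary 20E18, 20E32, 43A07\\[3mm]
{\bf Key words:} topological simplicity, amenability, locally normal
subgroup, commensurated subgroup, pro-$p$ group, valuation,
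Harder--Narasimhan filtration

\section{Introduction and statement of main results}

Let $\cS$ be the class of totally disconnected, locally compact groups
which are non-discrete, compactly generated and topologically simple. By
work of Wesolek~\cite{We1} and Gl\"ockner~\cite{Glo}, a $\sigma$-compact
$p$-adic Lie group is either elementary of finite construction rank, or
it has a subquotient in~$\cS$. Such a subquotient comes from an isotropic
simple algebraic group, and so it is not amenable. Groups in $\cS$ are
also basic building blocks outside Lie theory~\cite{CM}, but no
classification is available there.

Caprace, Reid and Willis asked whether a group in $\cS$ can be amenable
\cite[Question~2]{CRW}; the question also appears in \cite[\S5]{CM2}.
They gave a negative answer for groups with non-trivial centralizer
lattice, that is, groups admitting a non-trivial micro-supported action
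on a profinite space. We answer the question in general.

\begin{thm}\label{thmA}
No group in $\cS$ is amenable.
\end{thm}

The hypotheses are needed. There are infinite, finitely generated, simple
amenable groups~\cite{JM}, and there are non-discrete, topologically
simple amenable groups which are not compactly generated (see the
introduction of~\cite{CRW}). Theorem~\ref{thmA} implies a structure
theorem for general amenable groups.

\begin{thm}\label{thmB}
Let $G$ be a compactly generated, amenable locally compact group with
identity component~$G^\circ$. Then $G/G^\circ$ is compact, or $G$ has an
infinite discrete quotient.
\end{thm}

\begin{cor}\label{corC}
In a finitely generated amenable group~$\Gamma$, each commensurated
subgroup of infinite index is virtually contained in a normal subgroup of
infinite index. If $\Gamma$ is just infinite \emph{(}e.g., infinite and
simple\emph{)}, then each commensurated subgroup is finite or of finite
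index.
\end{cor}

Conclusions of the last kind were obtained earlier for finitely generated
just infinite branch groups~\cite{We2} and for various topological full
groups~\cite{CLB}.

\begin{cor}\label{corD}
A vertex-primitive group of automorphisms of an infinite, connected,
locally finite graph with isoperimetric constant zero has finite vertex
stabilizers.
\end{cor}

\begin{rem}
The proof has two branches. If commutator series in a compact open
subgroup descend quickly, then an almost invariant measure would allow us
to decrease a non-negative quantity indefinitely
(Section~\ref{secfast}). Otherwise we construct a harmonic valuation,
which is a substitute for a Moy--Prasad filtration
(Section~\ref{secval}), and show that it is incompatible with amenability
(Section~\ref{secslow}).

Products of finitely many conjugates of a locally normal subgroup are a
tool from~\cite{CRW}. The use of residuals of subnormal subgroups goes
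back to Wielandt. Lemma~\ref{round} is in the spirit of the
Schlichting--Bergman--Lenstra theorem~\cite{BL}. For Harder--Narasimhan
filtrations in modular lattices, and for the convex projection argument
which we adapt in Lemma~\ref{bary}, see Cornut~\cite{Cor}.
Section~\ref{secslow} is modelled on Furstenberg's positivity theorem for
Lyapunov exponents~\cite{Fur}.
\end{rem}

\section{Terminology, notation and basic facts}

We write $\cj gA:=gAg^{-1}$ and $[x,y]:=xyx^{-1}y^{-1}$. Logarithms have
base~$2$. For subgroups $A,B$, put $\iota(A,B):=\log[A:A\cap B]$. Then
$\iota$ satisfies the triangle inequality, and
\begin{equation}\label{prodind}
\iota(A_1\cdots A_r,B)\leq\textstyle\sum_i\iota(A_i,B)
\quad\text{if the $A_i$ normalize each other.}
\end{equation}

Until the end of Section~\ref{secslow}, we fix $G\in\cS$. It is
non-compact and unimodular. It acts faithfully and vertex-transitively,
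with compact open stabilizers, on a connected graph $X$ of finite
valency~$\Delta$. Fix a vertex~$o$. Let $|v|$ be the distance from $o$
to~$v$, and $|g|:=|go|$. Put $U:=G_o$, and let $U_n$ be the pointwise
stabilizer of the ball of radius $n$ about~$o$. If $A\lhd U$ and $v=go$,
we write $A^v:=\cj gA$. The \emph{depth} $\dep A$ of a non-trivial
subgroup or element of~$U$ is the largest $n$ such that it lies in~$U_n$.
We call it \emph{shallow} if its depth is at most~$1$.

\begin{numba}\label{crw}
By \cite[Theorem~A]{CRW}, no element of $G\setminus\{1\}$ has an open
centralizer, and no non-trivial virtually soluble subgroup has an open
normalizer.
\end{numba}

\begin{numba}\label{sn}
For a finite connected set $Y$ of vertices, let $K_Y$ be the group fixing
all vertices within distance~$1$ of~$Y$. Adding an adjacent vertex to $Y$
replaces $K_Y$ by a normal subgroup of bounded index. Hence $K_Y$ is
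subnormal in $G_y$ for each $y\in Y$, and $\iota(G_y,K_Y)=O(|Y|)$. Let
$A\neq\{1\}$ be subnormal in~$U$. Taking for $Y$ an initial part of a
geodesic from $o$ to a nearest vertex moved by~$A$, we find $g$ with
$|g|\leq\dep A$ such that $\cj gA$ is shallow and subnormal in~$U$.
\end{numba}

\begin{la}\label{gen}
There is $R\in\mathbb N$ with the following property. For each shallow
$x\in U$, there are conjugates $x_i=\cj{g_i}x$ \emph{(}$1\leq i\leq R$,
$|g_i|\leq R$\emph{)} such that every $g\in G$ lies in $\gamma U$ for a
word $\gamma$ of length at most $R|g|$ in the $x_i^{\pm1}$.
\end{la}
\begin{proof}
It suffices to treat $|g|\leq1$. The normal closure of $x$ is dense, and
hence vertex-transitive. A choice of conjugators and words which works
for~$x$ also works near~$x$, and $U\setminus U_2$ is compact.
\end{proof}

Recall that a finite group is \emph{quasinilpotent} if it equals its
generalized Fitting subgroup. This class is closed under quotients,
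subdirect products, subnormal subgroups and joins of subnormal subgroups.
For a profinite group~$C$, let $\omega(C)$ be the smallest closed normal
subgroup with pro-quasinilpotent quotient.

\begin{la}\label{fin}
Let $P$ be a finite group.
\begin{itemize}
\item[\rm(a)] If $P=\langle H,K\rangle$ with $H,K$ subnormal, then
$\omega(P)=\langle\omega(H),\omega(K)\rangle$.
\item[\rm(b)] If $|P|\leq2^M$ with $M\geq2$, then $\omega^j(P)=\{1\}$ for
some $j=O(\log^2M)$.
\end{itemize}
\end{la}
\begin{proof}
(a) The group $T:=\langle\omega(H),\omega(K)\rangle$ is subnormal, with
normal closure $N:=\omega(P)$. Suppose $T\neq N$. Passing to a quotient,
we may assume that $N$ is a product of non-abelian simple groups or an
elementary abelian $p$-group. Then $\omega(H)\lhd HN$ with quasinilpotent
quotient. In the first case, $H$ therefore normalizes every simple factor
of $N$ outside $\omega(H)$. The same holds for~$K$, so $T\lhd P$, a
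contradiction. In the second case $[N,O^p(H)]\leq\omega(H)$, and likewise
for~$K$. Wielandt's formula $O^p(P)=\langle O^p(H),O^p(K)\rangle$ gives
$[N,O^p(P)]\leq T$. Modulo $[N,O^p(P)]$, the group $P$ is quasinilpotent.
Hence $T=N$, again a contradiction.

(b) Factor out soluble radicals and socles alternately, and let $k_i$ be
the number of simple factors of the $i$th socle. As finite simple groups
have soluble outer automorphism groups, the next socle is a section of
the symmetric group of degree~$k_i$. So $4^{k_{i+1}}$ divides $k_i!$, and
$k_{i+1}\leq k_i/2$. There are thus $O(\log M)$ layers, and each soluble
layer has derived length $O(\log M)$ by~\cite{Gla}.
\end{proof}

\section{Structural results on locally normal subgroups}

Put $m:=2R^2+2R$. Call a closed subgroup $A\lhd U$ \emph{saturated} if
$\cj s{(A\cap U_m)}\leq A$ whenever $|s|\leq1$. By simplicity, a
non-trivial saturated subgroup has depth less than~$m$. If $A\lhd U$ is
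closed and shallow, then
\[
\Sigma(A):=\prod_{|v|\leq R}(A^v\cap U_{2R})
\]
is non-trivial by~\ref{crw}. It is also saturated. Indeed, choose a
shallow $x\in A$ and the $x_i$ as in Lemma~\ref{gen}. For
$y\in\Sigma(A)\cap U_{4R}$ we have $\cj{x_i}y=[x_i,y]y$ with
$[x_i,y]\in A^{g_io}\cap U_{2R}$, and similarly for~$x_i^{-1}$. This can
be applied $R$ times to an element of $\Sigma(A)\cap U_m$.

Let $O_p(U)$ be the largest closed normal pro-$p$ subgroup of~$U$. We
distinguish two cases.

\emph{Case} I: $O_p(U)=\{1\}$ for all primes~$p$. We put $L:=U$.

\emph{Case} II: $O_p(U)\neq\{1\}$ for some prime $p$, which we fix. By
\ref{sn}, $O_p(U)$ is shallow, so it contains the non-trivial saturated
subgroup $\Sigma(O_p(U))$. By compactness and Zorn's lemma it contains a
minimal non-trivial saturated subgroup, which we call~$L$.

In both cases, put $L_j:=L\cap U_j$. Then $\cj sL_j\leq L_{j-1}$ for
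$j\geq m$ and $|s|\leq1$. In particular, $G$ commensurates $L$ and
$\iota(L^v,L)=O(|v|)$. Fix $R'$ so large that
\[
F:=\textstyle\bigcup_{|v|\leq R'}L^v
\]
generates a vertex-transitive group. The set $F$ is invariant under
conjugation by~$U$.

\begin{prop}\label{propL}
In Case~{\rm II}, the following holds for non-trivial closed subgroups
$A\lhd U$ with $A\leq L$.
\begin{itemize}
\item[\rm(a)] $L$ is contained in a product of finitely many conjugates
of~$A$.
\item[\rm(b)] For each $k$ there is $r$, and for each $j\geq r$ there is
$j'$, such that $L_{j'}\leq\prod_{|v|\leq r}(A^v\cap L_j)$ whenever
$\dep A\leq k$.
\end{itemize}
\end{prop}

\begin{defn}\label{deffast}
In Case II, we say that $L$ is \emph{fast} if there are $\kappa>0$ and
$k_0$ such that $EU_N/U_N$ has nilpotency class greater than
$2^{\kappa N}$, for all $N$ and all closed $E\lhd U$ with $E\leq L$ and
$k_0\leq\dep E\leq\kappa N$. In Case~I, we always call $L$ fast.
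\end{defn}

\begin{prop}\label{propfast}
If $L$ is fast, then $G$ is not amenable.
\end{prop}

\begin{prop}\label{propslow}
If $L$ is not fast, then $G$ is not amenable.
\end{prop}

The last two propositions are proved in Section~\ref{secfast} and in
Sections~\ref{secval}--\ref{secslow}, respectively.\medskip

\noindent{\bf Proof of Proposition~\ref{propL}.}
Let $\dep A\leq k$. Choose $v$ with $|v|\leq k$ such that $A^v$ is
shallow and subnormal in~$U$. Let $\hat A\leq O_p(U)$ be the closed
subgroup generated by the $A^w$ with $w\in Uv$. The saturated subgroup
$\Sigma(\hat A)\cap L$ contains an open subgroup of the infinite
group~$A^v$. Minimality gives $L\leq\Sigma(\hat A)$.

For $j\geq r$, put $P(r,j):=\prod_{|w|\leq r}(A^w\cap L_j)$, a closed
normal subgroup of~$U$. For large~$j$ (in terms of~$k$) we have
$[\hat A,L_j]\leq P(k,j)$. Conjugating, we obtain first
$[L,L_{j+R}]\leq P(k+R,j-R)$, and then
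\[
[F,L_{j+R+R'}]\sub P(k+R+R',\,j-R-R').
\]
For large $j$, let $D_j\leq L$ be the closed subgroup generated by
$[F,L_j]$. It does not depend on~$A$, so (b) follows once $D_j$ is known
to be open in~$L$.

Now $D_j$ is normal in $U$, and non-trivial by~\ref{crw}. Each
$\gamma\in F$ conjugates $D_j\cap L_j$ into~$D_j$, so $G$
commensurates~$D_j$. By Dietzmann's lemma, a finite, conjugation
invariant family of finite subgroups generates a finite group. Applied in
the quotient of $U$ by a suitable open subgroup of $D_j$ which is normal
in~$U$, this shows that $\hat D_j$ is commensurate with~$D_j$. Hence so
is $\Sigma(\hat D_j)$, which contains~$L$. This proves~(b).

Dietzmann's lemma in $U/P(k,j)$ shows that $\hat A$, and hence~$L$, lies
in the abstract normal closure of $A$ in~$G$. Together with (b) this
gives~(a).\Punkt

\section{Proof of Proposition~\ref{propfast}}\label{secfast}

Let $w$ be a vertex and $C$ a compact subgroup of~$G$, assumed pro-$p$ in
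Case~II. We define the \emph{height} $\eta(C,w)$ and subgroups $C^{[k]}$
as follows.

In Case I, $\eta(C,w):=2^\ell-1$, where $\ell$ is least such that
$\omega^\ell(C)$ fixes~$w$; and $C^{[k]}:=\omega^k(C)$.

In Case II, $\eta(C,w)$ is the largest $\ell$ with $I_C^\ell w\neq0$ in
the permutation module $\F_p[Cw]$, where $I_C$ is the augmentation ideal;
and $C^{[k]}$ is the $k$th term of the closed lower central series.

In both cases, $\eta(C,w)\geq1$ if and only if $C$ moves~$w$. If $C_0$ is
subnormal in $C$, and $C_1,\ldots,C_r$ normalize each other, then
\begin{gather}
\eta(C_0,w)\leq\eta(C,w),\qquad
1+\eta(C,w)\leq[C:C_0]\,(1+\eta(C_0,w)),\label{h1}\\
\eta(C_1\cdots C_r,w)\leq\textstyle\sum_i\eta(C_i,w),\qquad
\eta(C^{[k]},w)\leq\eta(C,w)/k.\label{h2}
\end{gather}
In Case I these follow from the definition and Lemma~\ref{fin}\,(a). In
Case~II, use that $I_N\F_p[C]$ is a two-sided ideal for $N\lhd C$, that
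it contains $I_C^p$ if $[C:N]=p$, and that $I_{C^{[k]}}\sub I_C^k$.
Moreover, a closed normal subgroup of $C$ of index at most $2^M$ contains
$C^{[c(M)]}$, where $c(M)=O(\log^2M)$ in Case~I and $c(M)=M+1$ in
Case~II.

The next lemma replaces an almost normal subgroup by a normal one,
without much increase in height. Integrals over $U$ refer to Haar
probability measure.

\begin{la}\label{round}
Let $E_0\lhd U$ be closed, and pro-$p$ in Case~{\rm II}. Let $B\leq E_0$
be closed and subnormal in $U$, and normal in a subgroup $Q\leq U$. Let
$M\in\mathbb N$ bound $\iota(U,Q)$ and all $\iota(B,\cj uB)$, $u\in U$.
For $0<\ve<1$ there is a closed $E\lhd U$ with $E\leq E_0$ and
$\iota(B,E)=O(M^4/\ve^4)$ such that, for each vertex~$w$,
\[
\eta(E,w)\leq2\,\eta(\cj uB,w)
\]
for all $u\in U$ outside a set of measure at most~$\ve$.
\end{la}
\begin{proof}
Put $r:=\lceil4(M+1)/\ve\rceil$ and $\lambda:=\ve^2/(4Mr^2)$. Consider
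the closed $E\lhd U$ inside $E_0$ with
\[
\int\iota(B\cap E,\cj uB)\,du+\lambda\,\iota(B,E)\leq M.
\]
The group $E_0$ is one of them. Along a descending chain of such groups,
$B\cap E$ becomes stationary. So there is a minimal one,~$E$, and
$\iota(B,E)\leq M/\lambda$.

Let $\wb E$ be the quotient of $E$ by the intersection of its maximal
open normal subgroups. It is a product of finite simple groups, so the
image $W$ of $B\cap E$ is normal in it. Let $Y=E/E_1$ be a non-trivial
finite $U$-invariant quotient of~$\wb E$, and let $W_Y$ be the image
of~$W$. Replacing $E$ by $E_1$ increases $\iota(B,E)$ by $\log|W_Y|$, and
decreases $\iota(B\cap E,\cj uB)$ by at least $\iota(W_Y,\cj uW_Y)$. By
minimality,
\begin{equation}\label{min}
\int\iota(W_Y,\cj uW_Y)\,du<\lambda\log|W_Y|.
\end{equation}

\emph{Step} 1. \emph{For every open $N\lhd\wb E$,}
\begin{equation}\label{spread}
z(N):=\int\log[\wb E:N\,\cj uW]\,du\leq\lambda\log[\wb E:N].
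\end{equation}
Let $\theta$ be the maximum of $z(N)/\log[\wb E:N]$ over the proper $N$
containing a fixed $U$-invariant open subgroup. The function
$z(N)-\theta\log[\wb E:N]$ is supermodular on the lattice of normal
subgroups. It therefore has a smallest maximizer~$N_0$, which is proper
and $U$-invariant. For $Y:=\wb E/N_0$ we get
$\log[Y:W_Y]=\theta\log|Y|$. Taking $N=WN_0$, we get
$\int\log[Y:W_Y\cj uW_Y]\,du\leq\theta^2\log|Y|$. Subtracting,
\[
\int\iota(W_Y,\cj uW_Y)\,du\geq\theta(1-\theta)\log|Y|=\theta\log|W_Y|.
\]
Hence $\theta<\lambda$ by (\ref{min}), which proves (\ref{spread}).

If $N\geq W$, then $z(N)\geq\log[\wb E:N]-M$. Thus
$\log[\wb E:W]\leq2M$. Choose $u_1,\ldots,u_r\in U$ independently, and
let $W_j:=\cj{u_j}W$. By (\ref{spread}), outside an event of probability
at most $2\lambda Mr^2=\ve^2/2$ we have
\begin{equation}\label{indep}
W_j\cdot\textstyle\bigcap_{i\neq j}W_i=\wb E\quad\text{for all $j$.}
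\end{equation}
Put $C_j:=\cj{u_j}B\cap E$. Let $q$ be the measure of the exceptional set
of $u$ for the vertex~$w$.

\emph{Step} 2: \emph{Case} I. If (\ref{indep}) holds, the subnormal
subgroups $C_1,C_2$ generate $E$ topologically. By
Lemma~\ref{fin}\,(a), one of them has the same height at $w$ as~$E$.
Hence $q^2\leq\ve^2$.

\emph{Step} 3: \emph{Case} II. Replace all groups by their images in the
symmetric group of~$Uw$. Let $I:=I_E$ and $\ell:=\eta(E,w)$. We work in
the graded algebra $\bigoplus_iI^i/I^{i+1}$ and its module
$\bigoplus_iI^iw/I^{i+1}w$. The leading terms of the elements $x-1$ with
$x\in E$ span a graded Lie algebra~$\mathfrak e$. Those with
$x\in\cj{u_j}Q\cap E$ span a subalgebra $\mathfrak q_j$ of codimension at
most~$M$. Those with $x\in C_j$ span an ideal $\mathfrak c_j$
of~$\mathfrak q_j$.

Assume (\ref{indep}). Then $I/I^2$ is spanned by elements each of which
lies in all but at most one of the~$\mathfrak c_j$. Some product of
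$\ell$ such elements does not annihilate~$w$. If $b_j$ of its factors lie
outside $\mathfrak c_j$, then $\sum_jb_j\leq\ell$.

Let $A_j^t$ be the span of the products of at least $t$ elements
of~$\mathfrak c_j$. For $\xi\in\mathfrak e$, we claim that
\[
A_j^t\,\xi\sub(\mathfrak e+\F_p)A_j^{t-M}.
\]
Indeed, for $c_i\in\mathfrak c_j$, the product $c_1\cdots c_t\xi$ is a
sum of terms consisting of an iterated bracket of $\xi$ with some of
the~$c_i$, followed by the remaining~$c_i$. Since $\mathfrak c_j$ raises
degrees in $\mathfrak e/\mathfrak q_j$, a bracket with $M$ of them lies
in~$\mathfrak q_j$. A bracket with $M+i$ of them, $i\geq1$, therefore
lies in~$A_j^i$. This proves the claim.

Moving the $b_j$ factors to the left, one after the other, we obtain
$\eta(C_j,w)\geq\ell-(M+1)b_j$. So $\eta(C_j,w)\geq\ell/2$ for all but at
most $2(M+1)$ indices~$j$. Hence $q\leq2(M+1)/r+\ve^2/2\leq\ve$.
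\end{proof}

From now on, $n$ is a large integer.

\begin{la}\label{hull}
Let $A\lhd U$ be closed, with $A\leq L$ and $\dep A=O(n)$. There are
vertices $v_1,\ldots,v_R$ with $|v_i|\leq\dep A+R$ and a closed subgroup
$B=B(A)\leq L$ with the following properties.
\begin{itemize}
\item[\rm(a)] $B$ is subnormal in $U$, and normal in some $Q\leq U$ with
$\iota(U,Q)=O(n)$.
\item[\rm(b)] $\eta(B,w)\leq\sum_i\eta(A^{v_i},w)$ for all $w$.
\item[\rm(c)] $\iota(A^v,B)=O(n^2)$ for $|v|=O(n)$, and
$\iota(B,\cj uB)=O(n^2)$ for $u\in U$.
\end{itemize}
\end{la}
\begin{proof}
By \ref{sn}, some $A^{v_0}\leq U$ with $|v_0|\leq\dep A$ contains a
shallow element~$x$. Take $x_i,g_i$ as in Lemma~\ref{gen} and put
$v_i:=g_iv_0$, so that $x_i\in A^{v_i}$. Let $Q:=K_Y$, where $Y$ is a
union of geodesics from $o$ to the~$v_i$. Put
\[
P:=\textstyle\prod_i(A^{v_i}\cap Q),\qquad B:=P\cap L.
\]
Then (a) and (b) hold by \ref{sn}, (\ref{h1}) and (\ref{h2}). Also
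$\iota(P,B)=O(n)$, by (\ref{prodind}).

If $y\in P$ and $\cj{x_i}y\in Q$, then $[x_i,y]\in A^{v_i}\cap Q$ and so
$\cj{x_i}y\in P$. Thus $\iota(\cj{x_i}P,P)=O(n)$, and likewise
for~$x_i^{-1}$. If $|v|=O(n)$, then $v=\gamma v_1$ for a word $\gamma$ of
length $O(n)$ in the~$x_i^{\pm1}$. Hence
$\iota(A^v,P)\leq\iota(A^{v_1},P)+\iota(\cj\gamma P,P)=O(n^2)$. The
second bound in (c) follows from the first and (\ref{prodind}).
\end{proof}

\begin{la}\label{growth}
Assume that $L$ is fast. There is $c_1\geq1$ such that the following
holds for each fixed $k$ and all large~$n$. Let $E,A,E'$ be closed normal
subgroups of $U$ contained in~$L$.
\begin{itemize}
\item[\rm(a)] If $\dep E\leq n$, then $(E^{[c(n^{21})]})^{[k]}$ is
non-trivial and has depth at most~$c_1n$.
\item[\rm(b)] If $A^v$ is shallow and subnormal in $U$, with
$|v|\leq c_1n$ and $\iota(A^v,E')\leq n^{21}$, then $E'\not\leq U_n$.
\end{itemize}
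\end{la}
\begin{proof}
\emph{Case} I. There is $\rho$ such that $\omega(C)\not\leq U_\rho$ for
all shallow closed subnormal $C\leq U$. Otherwise the preimages of the
generalized Fitting subgroups of the groups $U/U_j$ intersect in a
non-trivial pro-quasinilpotent normal subgroup. As all $O_p(U)$ are
trivial, this is a product of finite non-abelian simple groups, contrary
to~\ref{crw}. By~\ref{sn}, it follows that
$\dep\omega(C)\leq\dep C+\rho$ for all non-trivial closed
subnormal~$C$. Since $c(n^{21})=O(\log^2n)$, we get~(a). We also get (b),
because $E'$ contains $(A^v)^{[c(n^{21})]}$.

\emph{Case} II. By \ref{crw} and compactness, there is $k_1$ with
$[x,U_{k_0}]\not\sub U_{k_1}$ for all $x\in U\setminus U_{k_0}$. Hence
$\dep(E\cap U_{k_0})\leq\max(k_1,\dep E)$. Now (a) follows by applying
Definition~\ref{deffast} twice.

For (b), note that $\iota(L,L_N)\geq2^{\kappa N}$ for large~$N$. Put
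$b(j):=\max_{|s|\leq1}\iota(\cj sL_j,L_j)$. Since
$\iota(L_j,L_{j+1})\leq\Delta b(j)$, some $j$ with $m+2R\leq j\leq n-R$
has $b(j)\geq2^{\kappa n/2}$. Choose a shallow $x\in A^v$, take $x_i,g_i$
as in Lemma~\ref{gen}, and put $v_i:=g_iv$. Conjugation by $x_i^{\pm1}$
maps $L_j\cap G_{v_i}$ into $(A^{v_i}\cap L)L_j$. Therefore
\[
b(j)\leq R\max_i\big(O(n)+\iota(A^{v_i},U_j)\big)
\leq R\big(O(n)+\iota(A^v,U_n)\big).
\]
Thus $\iota(A^v,U_n)>n^{21}$ for large~$n$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{propfast}.}
Suppose that $G$ is amenable. Fix a large~$n$ and put $\ve:=n^{-3}$. By
Reiter's condition, there is a finitely supported probability measure
$\mu$ on the vertices with $\|g\mu-\mu\|_1\leq\ve$ for $|g|\leq n^2$.
Call a property of $w$ \emph{likely} if it fails with $\mu$-probability
$O(\ve)$. All implied constants below are independent of $n$, $\mu$
and~$E$.

Let $\cE$ be the set of non-trivial closed $E\lhd U$ with $E\leq L$ and
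$\dep E\leq n$. It contains~$L$. For $E\in\cE$, fix a group $B(E)$ as in
Lemma~\ref{hull} and put
\[
\Pi(E):=\int\log\big(1+\eta(B(E),w)\big)\,d\mu(w)\in[0,\infty).
\]
Given $E\in\cE$, we shall find $E'\in\cE$ with
$\Pi(E')\leq\Pi(E)-\frac1{2R}\log\frac43$, which is absurd.

Put $B:=B(E)$, $k:=8R^2$ and $A:=(E^{[c(n^{21})]})^{[k]}$. By
Lemma~\ref{growth}\,(a), $\dep A\leq c_1n$. Let $|v|=O(n)$, let $Y$ be a
geodesic from $o$ to~$v$, and put $B_0:=B\cap E^v\cap K_Y$. This group is
subnormal in $G_v$ and in~$B$, and $\iota(E^v,B_0)=O(n^2)$. By
(\ref{h1}),
\begin{equation}\label{worst}
1+\eta(E^v,w)\leq2^{O(n^2)}\big(1+\eta(B,w)\big)\quad\text{for all $w$.}
\end{equation}
Apply Lemma~\ref{round} to $B_0\leq E^v\lhd G_v$, with $M=O(n^2)$. We
obtain $E^*\lhd G_v$ with $\iota(E^v,E^*)\leq n^{21}$, whence
$A^v\leq(E^*)^{[k]}$. Since $\mu$ is almost invariant under~$G_v$, the
inequality $\eta(E^*,w)\leq2\eta(B_0,w)$ is likely. So, for each
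such~$v$,
\begin{equation}\label{gain}
\eta(A^v,w)\leq2\,\eta(B,w)/k\quad\text{is likely.}
\end{equation}

Next apply Lemma~\ref{round} to $B_1:=B(A)\leq L\lhd U$, and call the
resulting group~$E'$. By Lemmas~\ref{hull}\,(c) and~\ref{growth}\,(b),
$E'\in\cE$. Let $v_1,\ldots,v_R$ be the vertices belonging to~$B_1$. For
each $g$ with $|g|\leq n+R$, almost invariance and (\ref{gain}) make it
likely that
\begin{equation}\label{chain}
\eta(\cj g{E'},w)\leq2\,\eta(\cj gB_1,w)
\leq2\textstyle\sum_i\eta(A^{gv_i},w)\leq\eta(B,w)/(2R).
\end{equation}
By Lemma~\ref{hull}\,(b), it is thus likely that
$\eta(B(E'),w)\leq\eta(B,w)/2$.

For an arbitrary $w$, the first two inequalities in (\ref{chain}) hold
with $g$ replaced by $gu$, for some $u\in U$. Since $A\lhd E$,
(\ref{worst}) shows that the integrand of $\Pi(E')$ never exceeds that of
$\Pi(E)$ by more than $O(n^2)$.

Finally, $E'$ contains an element of depth at most~$n$. By
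Lemma~\ref{gen}, $R$ of its conjugates, with conjugators of length at
most $n+R$, have no common fixed vertex. So $E'$ moves $w$ with
probability at least $1/R-\ve$. By (\ref{chain}) with $g=1$, we have
$\eta(B,w)\geq1$ with probability at least $1/R-O(\ve)$. Altogether,
\[
\Pi(E')\leq\Pi(E)-\big(1/R-O(\ve)\big)\log\tfrac43+O(n^2\ve),
\]
which suffices for large~$n$.\Punkt

\section{Harmonic valuations}\label{secval}

We are now in Case II. Write $\dim P:=\log_p|P|$ for a finite
$p$-group~$P$. A \emph{filtration} of a pro-$p$ group $V$ is a function
$t\colon V\to[0,\infty]$, infinite only at~$1$, whose level sets
$T_a:=\{t\geq a\}$ ($a<\infty$) are open normal subgroups. It is a
\emph{valuation} if $t([y,z])\geq t(y)+t(z)$ for all $y,z$. On a finite
section $Y/Y'$ it induces the subgroups $(T_a\cap Y)Y'/Y'$, and we put
\[
\tr(t|Y/Y'):=\int_0^\infty\dim\big((T_a\cap Y)Y'/Y'\big)\,da .
\]
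This trace is additive in extensions of sections. The sum $t\oplus t'$ is
the filtration with level sets $\prod_{a+b\geq c}(T_a\cap T'_b)$,
$c\geq0$. Sums of valuations are valuations. Two chains in a modular
lattice generate a distributive lattice. So for finite $V$ we have
$\tr(t\oplus t'|V)=\tr(t|V)+\tr(t'|V)$, and hence
\begin{equation}\label{conc}
\tr(t\oplus t'|Y)\geq\tr(t|Y)+\tr(t'|Y)\quad\text{for $Y\lhd V$.}
\end{equation}
For an open $\Lambda\lhd V$, put
\begin{gather*}
\Psi_a(t):=\int_0^a\dim(V/T_b)\,db,\\
\gap_a(t,\Lambda):=\int_0^a\dim\big(\Lambda/(\Lambda\cap T_b)\big)\,db
+\int_a^\infty\dim\big(T_b/(\Lambda\cap T_b)\big)\,db .
\end{gather*}
Given finitely many filtrations $t^i$, and writing $\av$ for the average,
we have
\begin{equation}\label{obj}
a\dim(V/\Lambda)-\av_i\tr(t^i|V/\Lambda)
=\av_i\big(\Psi_a(t^i)-\gap_a(t^i,\Lambda)\big).
\end{equation}
This is a supermodular function of~$\Lambda$. It does not decrease when
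$\Lambda$ is multiplied by $\bigcap_iT^i_a$. So it has a largest
maximizer~$\Lambda_a$, which can be computed in any finite quotient of
$V$ by a subgroup of $\bigcap_iT^i_a$.

For $\Lambda'\leq\Lambda$, the value at $\Lambda$ minus the value
at~$\Lambda'$ is $\av_i\tr(t^i|\Lambda/\Lambda')-a\dim(\Lambda/\Lambda')$.
With supermodularity, this shows that $\Lambda_a$ decreases with $a$ and
increases with the~$t^i$. If all $t^i$ are equal to $t$, then
$\Lambda_a=T_a$. Hence $\Lambda_a\leq\prod_iT_a^i$, and the $\Lambda_a$
are the level sets of a filtration~$\beta$, the \emph{barycentre} of
the~$t^i$. It is monotone in the $t^i$, and commutes with scaling and
with adding constants. Put $\Lambda_{>a}:=\{\beta>a\}$.

\begin{la}\label{bary}
\begin{itemize}
\item[\rm(a)]
$\Psi_a(\beta)=\av_i\big(\Psi_a(t^i)-\gap_a(t^i,\Lambda_a)\big)$.
\item[\rm(b)] Let $a\leq b$ and $Y\leq\Lambda_a/\Lambda_{>b}$. If $Y$ is
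$V$-invariant, or if $\Lambda_a/\Lambda_{>b}$ is abelian, then
$\av_i\tr(t^i|Y)\leq\tr(\beta|Y)$.
\item[\rm(c)] $\beta(y)\geq\av_it^i(y)$ for all $y\in V$.
\item[\rm(d)] If the $t^i$ are valuations, then so is $\beta$.
\end{itemize}
\end{la}
\begin{proof}
(a) The maximum of (\ref{obj}) is a convex function of $a$ which vanishes
at~$0$ and has derivative $\dim(V/\Lambda_a)$ almost everywhere. So it
equals $\Psi_a(\beta)$.

(b) Filtering $Y$ by the $\Lambda_c$, we reduce to $a=b$. For invariant
$Y$, use that $\Lambda_{>a}$ also maximizes (\ref{obj}). If the section
is abelian, then $\av_i\tr(t^i|Y)-a\dim Y$ is supermodular on all its
subgroups, and so has an invariant maximizer.

(c) Apply (b) to the normal closure of $y$ in
$\Lambda_a/\Lambda_{>a}$, where $a=\beta(y)$.

(d) We may assume that $V$ is finite. Put
$\langle t,t'\rangle:=\iint\dim(T_a\cap T'_b)\,da\,db$ and
$\|t\|^2:=\langle t,t\rangle$. Since two filtrations split
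simultaneously, $\|t\oplus t'\|^2=\|t\|^2+2\langle t,t'\rangle+\|t'\|^2$,
and $\|t\|^2-2\langle t,t'\rangle+\|t'\|^2>0$ for $t\neq t'$. By (b), we
have $\av_i\langle\pi,t^i\rangle\leq\langle\pi,\beta\rangle$ for every
filtration~$\pi$. By (a) and (\ref{obj}), equality holds for $\pi=\beta$.

Let $\pi$ minimize $\|\pi\|^2-2\langle\pi,\beta\rangle$ on the closed
cone of valuations. Scaling gives $\|\pi\|^2=\langle\pi,\beta\rangle$.
Comparing with $\pi\oplus\ve t^i$ and using (\ref{conc}), we get
$\langle\pi,t^i\rangle\geq\langle\beta,t^i\rangle$. Averaging yields
$\langle\pi,\beta\rangle\geq\|\beta\|^2$. Hence
$\|\pi\|^2-2\langle\pi,\beta\rangle+\|\beta\|^2\leq0$, and $\beta=\pi$.
\end{proof}

From now on, $V:=L_m$. Let $t$ be a $U$-invariant valuation of~$V$.
Extended by $0$ on $L\setminus V$, it is a valuation of~$L$. For $v=go$,
put $t^v(y):=t(g^{-1}yg)$. If $v$ is a neighbour of~$o$, then
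$V\leq L^v$, so $t^v$ restricts to a valuation of~$V$. Let $\mathcal Tt$
be the barycentre of these $\Delta$ valuations. It is again a
$U$-invariant valuation of~$V$. The symbol $\av_v$ will denote the
average over the neighbours of~$o$.

\begin{prop}\label{harm}
If $L$ is not fast, then $V$ has a $U$-invariant valuation $h$ with
$\mathcal Th=h$.
\end{prop}
\begin{proof}
For each large $k$, there are $N$ and a closed $E\lhd U$ with $E\leq L$
such that $d:=\dep E$ satisfies $k\leq d\leq N/k$, and $EU_N/U_N$ has
class at most $2^{N/k}$. Give weight~$1$ to $E$ and weight $i+1$ to
$L_{N+i}$, for $i\geq0$. For $a>0$, let $T_a$ be the closed subgroup
generated by the iterated commutators of total weight at least~$a$. These
are the level sets of a $U$-invariant valuation $t$ of~$V$. It is at
least~$1$ on~$E$, zero outside~$L_d$, and at most $2^{N/k}$
outside~$L_N$. Define
\[
u_0:=t,\qquad u_{i+1}:=t\oplus\mathcal Tu_i .
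\]
This is an increasing sequence of $U$-invariant valuations, and
\begin{equation}\label{super}
u_{i+1}(y)\geq\av_vu_i^v(y)\quad\text{for $y\in V$}
\end{equation}
by Lemma~\ref{bary}\,(c). Let $M_i$ be the maximum of $u_i$ on
$V\setminus L_{m+1}$. An element of $V$ of depth $j>m$ has a conjugate of
depth $j-1$, with conjugator of length~$1$. So (\ref{super}) gives
\begin{equation}\label{harnack}
u_i\leq\Delta^jM_{i+j}\quad\text{on $V\setminus L_{j+1}$,}
\end{equation}
and in particular $M_d\geq\Delta^{-d}$. On the other hand, induction
shows that $u_i\leq(i+1)2^{N/k}$ outside $L_{N-i}$, for $i\leq N/2$.
Hence $\log(M_{\lfloor N/2\rfloor}/M_d)=o(N)$ as $k\to\infty$. We can
therefore choose $i_0$ and $I$, with $I\to\infty$ as $k\to\infty$, such
that $M_{i_0+I}\leq2M_{i_0}$. Rescale so that $M_{i_0}=1$.

\emph{Claim. For each $a\in\mathbb N$ there are $j$ and $e$, independent
of~$k$, such that $u_i\geq a$ on $L_j$ for all $i\geq i_0+e$.}

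The normal subgroup $\{u_{i_0}\geq1\}$ has depth at most~$m$. The closed
normal subgroups of $U$ of depth at most $m$ form a compact set, and none
of them is nilpotent, by~\ref{crw}. So the $2a$th terms of their lower
central series have bounded depth. Thus $A:=\{u_{i_0}\geq2a\}$ has depth
bounded in terms of~$a$. Let $r$ be given by
Proposition~\ref{propL}\,(b). Suppose that $i\geq i_0$ and
$u_i\geq\theta$ on~$L_j$, where $j\geq m$ and $0\leq\theta\leq2a$. For
$|w|\leq r$ and $y\in A^w\cap L_{j+r}$, iterating (\ref{super}) gives
\[
u_{i+r}(y)\geq\theta+\Delta^{-r}(2a-\theta).
\]
By Proposition~\ref{propL}\,(b), the same bound holds on some~$L_{j'}$.
Starting from $\theta=0$, a bounded number of repetitions proves the
claim.

Fix $j$, and let $i_0+I/4\leq i\leq i_0+I/2$. By (\ref{harnack}) and the
claim, the functions $u_i$ on $V\setminus L_j$ are uniformly bounded and
constant on the cosets of a fixed open subgroup, once $k$ is large. They
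increase with~$i$. We can thus choose $i=i(k)$ in this range so that,
along a subsequence of the~$k$, both $u_i$ and $u_{i+1}$ converge to the
same $U$-invariant valuation~$h$, uniformly on each $V\setminus L_j$.

Up to any fixed level, the barycentres are computed in a fixed finite
quotient, where they depend continuously on the data. Hence
$\mathcal Tu_i\to\mathcal Th$. Up to that level, the level sets of
$\mathcal Tu_i$ contain $L_d$ for large~$k$, and then they are also the
level sets of $u_{i+1}=t\oplus\mathcal Tu_i$. So $\mathcal Th=h$.
\end{proof}

\section{Proof of Proposition~\ref{propslow}}\label{secslow}

Let $h$ be as in Proposition~\ref{harm}, with level sets~$\Lambda_a$.
Let $v$ be a neighbour of~$o$. As $G$ is simple, the relative index
homomorphism of the commensurated subgroup $V$ is trivial, so
$[V:V\cap V^v]=[V^v:V\cap V^v]$. Hence, for $b>0$,
\[
\dim\big(V/(V\cap\Lambda_b^v)\big)=\dim(V/\Lambda_b)
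+\dim\big(\Lambda_b^v/(V\cap\Lambda_b^v)\big).
\]
The last term is bounded, and vanishes for large~$b$. So
$\Psi_a(h^v)-\Psi_a(h)$ is bounded independently of~$a$. By
Lemma~\ref{bary}\,(a), so is $\gap_a(h^v,\Lambda_a)$. It follows that
\begin{equation}\label{flux}
\iota(\Lambda_a,\Lambda^v_{a-\theta})=O(1/\theta)
\quad\text{uniformly for $a>\theta>0$.}
\end{equation}
In particular, there is $J$ such that $\cj s\Lambda_a\leq\Lambda_{a-J}$
for $|s|\leq1$ and $a>J$.

Let $K$ be a large parameter; all constants will be independent of it.
Unless stated otherwise, levels lie in $[1.2K,1.8K]$. The elements
occurring below lie in $\Lambda_{K-O(1)}$, which is abelian modulo
$\Lambda_{1.9K}$. We therefore use additive notation, write $gy$ for
$\cj gy$, and write $(g-1)y$ for $[g,y]$. For a constant~$C$, put
\[
Z_a:=\{z\in\Lambda_K\colon(\gamma-1)z\in\Lambda_{a+C}
\text{ for all }\gamma\in F\},\qquad\Gamma_a:=\Lambda_a+Z_a .
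\]
These are open subgroups of~$V$, normal in~$U$. Each $s$ with $|s|\leq1$
has the form $\gamma_1\cdots\gamma_ku$, with $\gamma_i\in F$, $u\in U$
and $k$ bounded. So we can fix $C\geq1$ such that
\begin{equation}\label{central}
sz\equiv uz\mod\Lambda_{a+3J+2}\quad\text{for all $z\in Z_a$.}
\end{equation}
Then $\Gamma_a^v=\Lambda_a^v+Z_a\leq\Gamma_{a-J}$ for each neighbour $v$
of~$o$. Let $f$ be the function with level sets~$\Gamma_a$, and let
$f^v(y):=f(g^{-1}y)$ for $v=go$. Passing from $h$ to $f$ pushes the
almost central elements to the deeper level where they cease to look
central. The next lemma says that this preserves harmonicity.

\begin{la}\label{semi}
If $a\leq b\leq a+1$ and $Y\leq\Gamma_a/\Gamma_{>b}$, then
$\av_v\tr(f^v|Y)\leq b\dim Y$. In particular, $\av_vf^v(y)\leq f(y)$.
\end{la}
\begin{proof}
Only levels $e\in[a-J,b+J]$ of $f^v$ matter, and for these
$Z_e\leq Z:=Z_{a-J}$. By (\ref{central}), $Z\cap\Lambda_e^v=Z\cap\Lambda_e$
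for all $e\leq b+J$. Moreover,
\begin{equation}\label{pure}
Z\cap(\Lambda_e^v+\Lambda_e)\leq\Lambda_e\quad\text{for $e\leq b+J$.}
\end{equation}
Indeed, suppose that $z$ belongs to the left hand side and $c:=h(z)<e$.
On the cyclic group generated by $z$ in $\Lambda_c/\Lambda_{>c}$, each
$h^{v'}$ is at least~$c$, and $h^v$ is at least~$e$. This contradicts
Lemma~\ref{bary}\,(b).

Let $Y_0$ be the intersection of $Y$ with the image of $Z\cap\Gamma_a$.
If $z\in Z$ lies in $\Gamma^v_e+\Gamma_{>b}$ with $e>b$, then
$z\in\Gamma_{>b}$ by (\ref{pure}). Thus $\tr(f^v|Y_0)\leq b\dim Y_0$.

The quotient $Y/Y_0$ embeds in $(\Lambda_a+Z)/(\Lambda_{>b}+Z)$. This is
the quotient of $\Lambda_a/\Lambda_{>b}$ by the image $D$ of
$Z\cap\Lambda_a$. Let $\tilde Y\geq D$ be the preimage of~$Y/Y_0$. By
(\ref{pure}), applied at level $\min(a,e)$, we have
\[
(\Lambda^v_e+Z)\cap(\Lambda_a+Z)=(\Lambda^v_e\cap\Lambda_a)+Z .
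\]
Hence $\tr(f^v|Y/Y_0)\leq\tr(h^v|\tilde Y)-\tr(h^v|D)$. Also
$\tr(h^v|D)\geq\tr(h|D)$. Now Lemma~\ref{bary}\,(b) gives
\[
\av_v\tr(f^v|Y/Y_0)\leq\tr(h|\tilde Y)-\tr(h|D)\leq b\dim(Y/Y_0).
\]
For the last assertion, take $a=b=f(y)$ and $Y=\langle y\rangle$.
\end{proof}

\begin{la}\label{two}
\begin{itemize}
\item[\rm(a)] For each $c$, the index of $\Lambda_a\cap Z_{a+c}$ in
$\Lambda_a$ is bounded independently of $a$ and~$K$.
\item[\rm(b)] If $y\in\Lambda_K$ and
$(\gamma'-1)(\gamma-1)y\in\Lambda_b$ for all $\gamma,\gamma'\in F$, then
$(\gamma-1)y\in\Lambda_{b-O(1)}$ for all $\gamma\in F$.
\end{itemize}
\end{la}
\begin{proof}
(a) Fix $c>0$. Consider the $\gamma\in G$ such that, for each $c'<c$, the
subgroup $\{y\in\Lambda_a\colon(\gamma-1)y\in\Lambda_{a+c'}\}$ has
bounded index in~$\Lambda_a$. By (\ref{flux}), for fixed $g\in G$ and
$\theta>0$, a subgroup of bounded index in $\Lambda_a$ is mapped by $g$
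into $\Lambda_{a-\theta}$. Hence these $\gamma$ form a normal subgroup
of~$G$. It contains $\Lambda_c$, and so it contains $F$ by
Proposition~\ref{propL}\,(a). For large $e$ and $|v|\leq R'$, the group
$\Lambda^v_e$ acts trivially on $\Lambda_a$ modulo $\Lambda_{a+c}$. As
$F$ is a finite union of cosets of these groups, only finitely many
$\gamma\in F$ need to be considered. This proves~(a).

(b) The hypothesis extends, with $b-O(1)$ in place of~$b$, to words
$\gamma,\gamma'$ of bounded length in~$F$. Their commutators therefore
fix $y$ modulo $\Lambda_{b-O(1)}$. For a fixed vertex~$v$, the group
$L^v$ consists of such words. So $\wb{[L^v,L^v]}$ fixes $y$ modulo
$\Lambda^v_{b-O(1)}$. By Proposition~\ref{propL}\,(a), $F$ lies in a
finite product of groups $\wb{[L^v,L^v]}$.
\end{proof}

\begin{la}\label{descent}
There is $\rho_0$ such that the following holds for all large~$K$. If
$f(y)\in[1.4K,1.6K]$, then $f(gy)<f(y)$ for some $g$ with
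$|g|\leq\rho_0$.
\end{la}
\begin{proof}
Otherwise there are $K_n\to\infty$ and $y_n$, with $a_n:=f(y_n)$ in the
stated range, such that $f(gy_n)\geq a_n$ for $|g|\leq n$. Fix $c$ with
$(\gamma-1)\Gamma_a\leq\Lambda_{a-c}$ for all $\gamma\in F$. Choose
arbitrary $\gamma_n\in F$, and put $z_n:=(\gamma_n-1)y_n$. For fixed
$g\in G$, the element $\cj g\gamma_n$ is a word $\sigma_1\cdots\sigma_k$
of bounded length in~$F$. Hence, for large~$n$,
\[
gz_n=\textstyle\sum_i(\sigma_i-1)\sigma_{i+1}\cdots\sigma_k\,gy_n
\in\Lambda_{a_n-c}.
\]

Fix a free ultrafilter. Consider the sequences $(x_n)$ with
$x_n\in\Lambda_{a_n-O(1)}$, and give such a sequence the level
$\lim(f(x_n)-a_n)$. Modulo the sequences of infinite level, they form an
abstract $G$-module. Let $\Xi$ be the submodule generated by $(z_n)$, and
let $\Xi_b$ be the subgroup of elements of level at least~$b$. All
elements of $\Xi$ are represented in $\prod_n\Lambda_{a_n-c}$. By
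Lemma~\ref{two}\,(a), each $\Xi/\Xi_b$ is finite.

Suppose that $\Xi_b$ is $G$-invariant and contains an element $x$ of
level exactly~$b$. The average level of the neighbouring translates of
$x$ is at most~$b$, by Lemma~\ref{semi}. So they all have level~$b$, and
hence the whole orbit of $x$ does. Thus the elements of level greater
than~$b$ form an invariant subgroup. By induction, all $\Xi_b$ are
$G$-invariant.

For large $e$, the group $\Lambda_e$ acts trivially on $\Xi/\Xi_b$. By
Proposition~\ref{propL}\,(a), so does~$F$. As in the proof of
Lemma~\ref{two}\,(a), only finitely many elements of $F$ matter here, and
the $\gamma_n$ were arbitrary. So, for each $b$, there is an $n$ with
\[
(\gamma'-1)(\gamma-1)y_n\in\Gamma_{a_n+b}
\quad\text{for all $\gamma,\gamma'\in F$.}
\]
A third factor $\gamma''-1$ takes these elements into
$\Lambda_{a_n+b-c}$. Applying Lemma~\ref{two}\,(b) twice, we get
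$(\gamma-1)y_n\in\Lambda_{a_n+b-O(1)}$ for all $\gamma\in F$. For large
$b$ this means $y_n\in Z_{a_n+1}$, contrary to $f(y_n)=a_n$.
\end{proof}

Call $y$ \emph{$\ve$-harmonic at} a vertex $w$ if the average of $f^v(y)$
over the neighbours $v$ of $w$ is at least $f^w(y)-\ve$.

\begin{la}\label{angle}
Let $y,y'$ be $\ve$-harmonic at $w$, and put $z:=y'-y$. Suppose that
$f^{v_0}(z)\geq f^{v_0}(y)+\theta$ for a neighbour $v_0$ of~$w$, where
$0<\theta\leq1$ and $\ve\leq\theta/(4\Delta)$. Then
$f^w(z)\geq f^w(y)+\theta/(4\Delta)$.
\end{la}
\begin{proof}
We may assume $w=o$. Note that $f^{v_0}(y')=f^{v_0}(y)$. Put
$a:=\min(f(y),f(y'))$ and $b:=f(z)\geq a$. We may assume $b\leq a+1$;
otherwise $f(y)=f(y')=a$ and there is nothing to prove. We apply
Lemma~\ref{semi} in $\Gamma_a/\Gamma_{>b}$.

Suppose first that $f(y)\neq f(y')$. Then $b=a$, and $\langle z\rangle$
equals $\langle y\rangle$ or $\langle y'\rangle$ in this section. This
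gives $a\geq a-\ve+\theta/\Delta$, which is false. So $f(y)=f(y')=a$.

Multiply $y,y',z$ by the largest power of $p$ which does not kill both
$y$ and $y'$ in the section, obtaining $y_1,y_1',z_1$. Multiplication by
$p$ does not lower any~$f^v$. There are three possibilities.

If $y_1,y_1'$ are linearly independent, use the subgroup of order $p^2$
which they span. Its trace for $f^v$ is at least $f^v(y)+f^v(y')$, and
exceeds this by at least $\theta$ for $v=v_0$. So
$2b\geq2a-2\ve+\theta/\Delta$.

If they are dependent and $z_1\neq0$, then $\langle z_1\rangle$ is
generated by $y_1$ or by~$y_1'$. So $b\geq a-\ve+\theta/\Delta$.

If $z_1=0$, the subgroup $\langle y_1\rangle$ gives
$\av_v\max(f^v(y),f^v(y'))\leq b$. Hence
$\av_v\min(f^v(y),f^v(y'))\geq2a-2\ve-b$. The subgroup
$\langle z\rangle$ now gives $b\geq2a-2\ve-b+\theta/\Delta$.

In each case, $b-a\geq\theta/(2\Delta)-\ve\geq\theta/(4\Delta)$.
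\end{proof}

\noindent{\bf Proof of Proposition~\ref{propslow}.}
Fix $x\in\Lambda_1\setminus\{1\}$, and finitely many conjugates
$x_i=\cj{g_i}x$ which generate a vertex-transitive group. Let
$r:=\max_i|g_i|$ and $\ve:=(4\Delta)^{-r-1}$. Note that
$(x-1)\Gamma_a\leq\Gamma_{a+1}$.

Suppose that $y$ is $\ve$-harmonic at all $w$ with $|w|\leq r$. Then so
is $xy$, because $x\in U$. We have $f(xy-y)\geq f(y)+1$. Applying
Lemma~\ref{angle} along geodesics from~$o$, we get
$f^w(xy-y)>f^w(y)$, and hence $f^w(xy)=f^w(y)$, for $|w|\leq r$.

Apply this to $g_i^{-1}y$. It shows that $f(x_i^{\pm1}y)=f(y)$ whenever
$y$ is $\ve$-harmonic on the ball of radius $4r$ about~$o$. Each $g$ with
$|g|\leq\rho_0$ is a product of a word of bounded length in the
$x_i^{\pm1}$ and an element of~$U$. So there is $\rho$ with the following
property: if $y$ is $\ve$-harmonic on the ball of radius~$\rho$, then
$f(gy)=f(y)$ for $|g|\leq\rho_0$. By Lemma~\ref{descent}, \emph{no $y$
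with $f(y)\in[1.4K,1.6K]$ is $\ve$-harmonic on this ball}, for large~$K$.

Now suppose that $G$ is amenable. As $G$ is unimodular, $X$ has
isoperimetric constant zero~\cite{SW}. Choose a finite set $\Phi$ of
vertices whose edge boundary is very small compared with~$|\Phi|$, and
let $\Phi'$ be its $\rho$-neighbourhood. Only then choose $K$, large
compared with $\max_{w\in\Phi'}|w|$. There is $y$ with
$f(y)\in[1.5K-J,1.5K]$, since otherwise
$\Gamma_{1.5K}=\Gamma_{1.5K-J}$ would be a non-trivial compact normal
subgroup of~$G$.

The function $w\mapsto f^w(y)$ is $J$-Lipschitz on $\Phi'$ and its
neighbours. By Lemma~\ref{semi}, the amount by which it exceeds its
average over the neighbours of $w$ is non-negative. The sum of these
amounts over $\Phi'$ is at most $J$ times the size of the edge boundary
of~$\Phi'$, as the interior edges cancel. If $\Phi$ was chosen
sufficiently invariant, then $y$ is therefore $\ve$-harmonic on the ball
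of radius $\rho$ about some $go\in\Phi$. The element $g^{-1}y$
contradicts the preceding paragraph.\Punkt

\section{Proofs of the main results}

{\bf Proof of Theorem~\ref{thmA}.}
Combine Propositions~\ref{propfast} and~\ref{propslow}.\Punkt

\noindent{\bf Proof of Theorem~\ref{thmB}.}
We may assume that $G$ is totally disconnected and has no infinite
discrete quotient. By \cite[Theorem~A]{CM}, $G$ then has a cocompact
closed normal subgroup $N$ which is connected or has a non-compact,
non-discrete, topologically simple quotient. Since $N$ is compactly
generated and amenable, such a quotient would be an amenable group
in~$\cS$. So $N$ is connected, hence trivial, and $G$ is compact.\Punkt

\noindent{\bf Proof of Corollary~\ref{corC}.}
Let $H\leq\Gamma$ be commensurated, of infinite index. The closure $G$ of
the image of $\Gamma$ in the symmetric group of $\Gamma/H$ is totally
disconnected, locally compact, compactly generated, amenable and
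non-compact. By Theorem~\ref{thmB}, it has an open normal subgroup of
infinite index. Its preimage in $\Gamma$ has infinite index, and contains
a subgroup of finite index in~$H$ because $H$ has relatively compact
image. If $\Gamma$ is just infinite, this preimage is trivial, and $H$ is
finite.\Punkt

\noindent{\bf Proof of Corollary~\ref{corD}.}
The closure $G$ of the given group is primitive, compactly generated and
non-compact, and it is amenable by~\cite{SW}. By Theorem~\ref{thmB}, it
has an open normal subgroup $N$ of infinite index. A vertex-transitive
open subgroup has finite index, so $N$ is intransitive. By primitivity,
$N$ is trivial. Thus $G$ is discrete, and its compact vertex stabilizers
are finite.\Punkt

\begin{thebibliography}{99}
\bibitem{BL} G.\,M. Bergman and H.\,W. Lenstra, \emph{Subgroups close to
normal subgroups}, J. Algebra {\bf 127} (1989), 80--97.
\bibitem{CLB} P.-E. Caprace and A. Le Boudec, \emph{Commensurated
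subgroups and micro-supported actions}, J. Eur. Math. Soc. {\bf 25}
(2023).
\bibitem{CM} P.-E. Caprace and N. Monod, \emph{Decomposing locally
compact groups into simple pieces}, Math. Proc. Cambridge Philos. Soc.
{\bf 150} (2011), 97--128.
\bibitem{CM2} P.-E. Caprace and N. Monod, \emph{Future directions in
locally compact groups: a tentative problem list}, in: New Directions in
Locally Compact Groups, Cambridge Univ. Press, 2018; arXiv:1801.05187.
\bibitem{CRW} P.-E. Caprace, C.\,D. Reid and G.\,A. Willis, \emph{Locally
normal subgroups of totally disconnected groups. Part II: Compactly
generated simple groups}, Forum Math. Sigma {\bf 5} (2017), e12.
\bibitem{Cor} C. Cornut, \emph{On Harder--Narasimhan filtrations and
their compatibility with tensor products}, Confluentes Math. {\bf 10}
(2018); arXiv:1703.08047.
\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans.
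Amer. Math. Soc. {\bf 108} (1963), 377--428.
\bibitem{Gla} S.\,P. Glasby, \emph{The composition and derived lengths of
a soluble group}, J. Algebra {\bf 120} (1989), 406--413.
\bibitem{Glo} H. Gl\"ockner, \emph{Elementary $p$-adic Lie groups have
finite construction rank}, arXiv:1402.4919.
\bibitem{JM} K. Juschenko and N. Monod, \emph{Cantor systems, piecewise
translations and simple amenable groups}, Ann. of Math. {\bf 178} (2013),
775--787.
\bibitem{SW} P.\,M. Soardi and W. Woess, \emph{Amenability,
unimodularity, and the spectral radius of random walks on infinite
graphs}, Math. Z. {\bf 205} (1990), 471--486.
\bibitem{We1} P. Wesolek, \emph{Totally disconnected locally compact
groups locally of finite rank}, Math. Proc. Cambridge Philos. Soc.
{\bf 158} (2015); arXiv:1406.1526.
\bibitem{We2} P. Wesolek, \emph{Commensurated subgroups in finitely
generated branch groups}, J. Group Theory {\bf 20} (2017).
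\end{thebibliography}
\end{document}
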